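\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\bg}{\bar g}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Scalar curvature against a fixed measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Scalar curvature, Llarull rigidity, convergence in measure.}

\begin{abstract}
We integrate scalar curvature against the volume form of a fixed reference metric, and bound the result by its linear part plus a quadratic error. No gauge condition is needed. It follows that Llarull's rigidity theorem holds near every closed metric of positive Ricci curvature: a larger, $C^0$-close metric with larger scalar curvature must coincide with it. The size of the neighborhood depends only on the dimension and on the ratio of the Ricci lower bound to the curvature bound. The localized form of the same functional answers a question of Gromov in all dimensions: lower bounds on scalar curvature are preserved when uniformly bi-Lipschitz metrics converge in measure. An $L^p$ bound on the metrics and their inverses is already enough.
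\end{abstract}
\maketitle

\section{Introduction}

The scalar curvature $R_g$ depends on two derivatives of the metric $g$. Its linearization at a metric $\bg$ is
\[
\gamma_{\bg}h=-\Delta(\tr h)+\Div\Div h-\langle Ric,h\rangle ,
\]
and for a function $f$ we write the negative of the formal adjoint as
\[
\cS_f:=-\gamma_{\bg}^*f=f\,Ric-\nabla^2f+(\Delta f)\,\bg .
\]

A lower bound on $R_g$ nevertheless interacts with data of order zero. Llarull \cite{Lla} proved that a metric on the sphere is the round one if it is at least as large and has at least as much scalar curvature. Gromov \cite{Gro14} proved that lower bounds on scalar curvature survive $C^0$-limits, and Bamler \cite{Bam} found a second proof. This article treats one problem attached to each of these theorems.

\begin{definition}
A metric $\bg$ on a closed manifold is \emph{length rigid} if $g\ge\bg$ and $R_g\ge R_{\bg}$ force $g=\bg$. It is \emph{area rigid} if this remains true with $g\ge \bg$ weakened to $\wedge^2g\ge\wedge^2\bg$. We add the word \emph{locally} when $g$ ranges only over some $C^0$-neighborhood of $\bg$.
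\end{definition}

Gromov asked for verifiable criteria for rigidity \cite[Problem C]{Gro18}. Goette and Semmelmann proved area rigidity for K\"ahler metrics with $Ric>0$ \cite{GS01}. They also proved it for metrics with nonnegative curvature operator and $0<2Ric<R\,\bg$, when the Euler characteristic is nonzero \cite{GS02}. Bettiol and Goodman \cite{BG} treated a class of $4$-manifolds with nonnegative sectional curvature, and Sun and Dai \cite{SD} compared normal homogeneous metrics with invariant ones. On the local side, Yuan's volume comparison \cite{Yuan} gives length rigidity in a $C^2$-neighborhood of a strictly stable positive Einstein metric.

Our first result is a criterion for local rigidity that involves no topology, stability or special holonomy. Below, $|h|$ is the operator norm with respect to $\bg$. Given a positive function $f$, let $K>0$ be any constant with
\begin{equation}\label{eq:K}
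|\sec_{\bg}|\le K,\qquad |\nabla\log f|^2\le K,\qquad |\nabla^2\log f|\le K .
\end{equation}

\begin{theorem}\label{thm:rigid}
For every $n\ge2$ there is $\varepsilon_0=\varepsilon_0(n)>0$ with the following property. Suppose $(M^n,\bg)$ is closed, $f>0$ is smooth, \eqref{eq:K} holds, and
\[
\cS_f\ge s f\bg
\]
for a constant $s>0$. Let $g$ be a metric with $|g-\bg|\le\varepsilon_0s/K$, and assume one of the following:
\begin{itemize}
\item[(i)] $g\ge\bg$;
\item[(ii)] $\wedge^2g\ge\wedge^2\bg$ and $(\tr\cS_f)\bg-2\cS_f\ge sf\bg$.
\end{itemize}
If $R_g\ge R_{\bg}$, then $g=\bg$. More generally, if $R_g\ge R_{\bg}-\varepsilon_0s$, then
\begin{equation}\label{eq:stab}
\int_Mf\,|g-\bg|\,dv_{\bg}\le\frac4s\int_Mf\,(R_{\bg}-R_g)_+\,dv_{\bg}.
\end{equation}
\end{theorem}

\begin{remark}
The inequality $\cS_f\ge0$ is known as the \emph{substatic} condition (compare \cite{Bre}). In a weak form it is also necessary for local length rigidity, by Proposition \ref{prop:converse}. Theorem \ref{thm:rigid} concerns the local form of Gromov's problem, and makes no claim about metrics far from $\bg$.
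\end{remark}

The choice $f=1$ gives the following.

\begin{corollary}\label{cor:ricci}
Every closed metric with $Ric>0$ is locally length rigid, and every closed metric with $0<2Ric<R\,\bg$ is locally area rigid. In particular, for $n\ge3$, all positive Einstein metrics and all metrics of positive sectional curvature are locally area rigid.
\end{corollary}

The second problem is Gromov's question whether, in his limit theorem, uniform convergence can be relaxed to convergence in measure \cite[Section 3.1.3]{Gro23}. Some uniform control is needed (see Remark \ref{rem:wild}), and the natural one is a bound on the Lipschitz distance to the limit. Mazurowski and Yao \cite{MY} gave a partial answer in dimension three. Lee \cite{Lee} treated metrics that are close in $L^p$ under an additional non-collapsing assumption. We answer the question in all dimensions, for an arbitrary bound on the Lipschitz distance, and under a weaker hypothesis as well.

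\begin{theorem}\label{thm:measure}
Let $\bg$ and $g_m$ be smooth metrics on a manifold $M^n$, $n\ge2$, such that $g_m\to\bg$ locally in measure. Suppose that the functions
\[
\Lambda_m:=\max\{|g_m|,|g_m^{-1}|\}
\]
are bounded in $L^p_{\mathrm{loc}}(M,\bg)$ for some $p>\frac{n(n+1)}2$. If $\kappa$ is a continuous function and $R_{g_m}\ge\kappa$ for all $m$, then $R_{\bg}\ge\kappa$.
\end{theorem}

Our starting point is the idea that Lin and Yuan \cite{LY}, following \cite{Yuan}, used for volume comparison with respect to $Q$-curvature. They integrate the curvature of the varying metric against the volume form of the \emph{reference} metric. A pointwise curvature inequality then becomes an inequality for a functional whose second variation has a sign on a slice. Weighted integrals of this kind also appear in \cite{FM,BM}. We use
\[
\mathcal F(g)=\int_Mf\,R_g\,dv_{\bg}.
\]
In \cite{LY} the reference metric is a critical point, and so stability is required. Here the first variation already has a sign on the cone $g\ge\bg$, and it is enough to bound the remainder by $\|g-\bg\|^2_{L^2}$. On the other hand, the slice theorem is not available under $C^0$-closeness, and a change of gauge destroys the inequality $g\ge\bg$. The next estimate replaces both the slice theorem and the Morse lemma.

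\begin{theorem}\label{thm:key}
For every $n\ge2$ there are $\varepsilon_1,C_1>0$ with the following property. Suppose $(M^n,\bg)$ is closed, $f>0$ is smooth, and \eqref{eq:K} holds. If a metric $g=\bg+h$ and a continuous function $\sigma$ satisfy
\[
R_g\ge R_{\bg}+\sigma,\qquad |h|\le\varepsilon_1,\qquad|\sigma|\le\varepsilon_1K,
\]
then
\begin{equation}\label{eq:key}
\int_M\big(f\sigma+\langle\cS_f,h\rangle\big)\,dv_{\bg}\le C_1\int_Mf\big(K|h|^2+K^{-1}\sigma^2\big)\,dv_{\bg}.
\end{equation}
\end{theorem}

To prove it, we split the measure $f\,dv_{\bg}$ into pieces carried by small balls, and realize each piece as the ground state density of a Dirac operator of positive index. The operator combines the twisting of \cite{Lla,GS02} with Witten's deformation \cite{Wit}. Potentials of this type were used for scalar curvature comparison by Zhang \cite{Zha} and by Cecchini and Zeidler \cite{CZ}. Passing to a scalar operator through Kato's inequality is also a familiar step; see for instance \cite{Dav}.

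Section \ref{sec:prelim} fixes notation and describes the model balls. Section \ref{sec:dirac} derives a scalar inequality that holds for every metric on such a ball. Section \ref{sec:functional} expands this inequality and proves Theorem \ref{thm:key}. Theorems \ref{thm:rigid} and \ref{thm:measure} are proved in Section \ref{sec:main}, and Section \ref{sec:remarks} examines their hypotheses.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Notation}
All metrics are smooth. Unless another metric is indicated, $\nabla$, $\Delta$, $\tr$, $Ric$, $Rm$, $\langle\cdot,\cdot\rangle$ and $dv$ refer to $\bg$. Our convention is $Rm(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. We regard $h=g-\bg$ as an endomorphism and put
\[
b=(I+h)^{-1/2},\qquad J=\det(I+h)^{1/2}.
\]
Thus $g(bX,bY)=\langle X,Y\rangle$, $|d\psi|_g=|b\nabla\psi|$ and $dv_g=J\,dv$. The letter $C$ and the symbol $O(\cdot)$ involve constants that depend only on $n$.

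\subsection{Basic variational formulae}
For $|h|\le\frac12$,
\begin{equation}\label{eq:bJ}
b=I-\tfrac12h+O(|h|^2),\qquad J=1+\tfrac12\tr h+O(|h|^2).
\end{equation}
If $f=e^{-2\phi}$, then $\nabla^2f=f(4\,d\phi\otimes d\phi-2\nabla^2\phi)$, and therefore
\begin{equation}\label{eq:Sf}
\tfrac14\langle\cS_f,h\rangle=f\Big[\big(|\nabla\phi|^2-\tfrac12\Delta\phi\big)\tr h-h(\nabla\phi,\nabla\phi)+\tfrac12\langle\nabla^2\phi,h\rangle+\tfrac14\langle Ric,h\rangle\Big].
\end{equation}

\subsection{Model balls}
Let $B\subset\mathbb R^n$ be the open unit ball, and set
\[
\phi_0=(1-|x|^2)^{-1},\qquad\omega=\phi_0^2\ge1 .
\]
We fix a constant $\delta=\delta(n)>0$, small enough for the estimates of this section and the next.

\begin{definition}
A \emph{model} is a pair $(\bg,\phi)$ of the following kind. The metric $\bg$ is smooth on $\overline B$, has $|\sec_{\bg}|\le\delta$, and has $x$ as normal coordinates at $0$. The function is $\phi=\phi_0+\theta$, where $\theta\in C^\infty(\overline B)$ and $|\nabla\theta|+|\nabla^2\theta|\le\delta$.
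\end{definition}

By the Rauch and Hessian comparison theorems, $\bg$ differs from the Euclidean metric by $O(\delta)$, and $\nabla^2|x|^2=2\bg+O(\delta)$. Since
\[
\nabla\phi_0=\omega\nabla|x|^2,\qquad\nabla^2\phi_0=\omega\nabla^2|x|^2+2\omega^{3/2}\,d|x|^2\otimes d|x|^2,
\]
every model satisfies
\begin{equation}\label{eq:phi}
\omega^2-C\le|\nabla\phi|^2\le C\omega^2,\qquad\omega\,\bg\le\nabla^2\phi\le C\omega^{3/2}\bg .
\end{equation}

Write $[\psi]^2=|\nabla\psi|^2+\omega^2\psi^2$, and let $\cH$ be the space of $\psi\in W^{1,2}(B)$ for which $\|\psi\|_{\cH}^2:=\int_B[\psi]^2dv$ is finite. Choose a smooth $\eta:\mathbb R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. The cutoff functions $\eta_j=\eta(j(1-|x|^2))$ satisfy
\begin{equation}\label{eq:cutoff}
|\nabla\eta_j|\le C\omega^{1/2}.
\end{equation}
They show that $C_c^\infty(B)$ is dense in $\cH$. Put $\psi_0=e^{-\phi}\in\cH$ and
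\[
Q(\psi)=\int_B\big(|\nabla\psi|^2+(|\nabla\phi|^2-\Delta\phi)\psi^2\big)\,dv .
\]

\begin{lemma}\label{lem:gap}
For $\psi\in\cH$ we have $Q(\psi)=\int_B|\nabla\psi+\psi\nabla\phi|^2dv$. In particular, $Q\ge0$ and $Q(\psi+t\psi_0)=Q(\psi)$ for all $t\in\mathbb R$. If $\xi\in\cH$ and $\int_B\xi\psi_0\,dv=0$, then
\[
\|\xi\|_{\cH}^2\le C\,Q(\xi).
\]
\end{lemma}

\begin{proof}
The identity follows from integration by parts and density. It says that $Q(\psi_0w)=\int_B\psi_0^2|\nabla w|^2dv$.

The Euclidean Hessian of $\phi_0$ is at least $2I$, so the measure $e^{-2\phi_0}dx$ on $B$ satisfies a Poincar\'e inequality \cite{BL}. The measure $\psi_0^2\,dv$ is comparable to a constant multiple of this one. Hence $\int_B\xi^2dv\le CQ(\xi)$. By \eqref{eq:phi},
\begin{equation}\label{eq:pot}
|\nabla\phi|^2-\Delta\phi\ge\tfrac12\omega^2-C,
\end{equation}
so $\|\xi\|^2_{\cH}\le C\big(Q(\xi)+\int_B\xi^2dv\big)$. The two estimates give the lemma.
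\end{proof}

\section{Witten's operator and pairs of metrics}\label{sec:dirac}

Throughout this section $(\bg,\phi)$ is a model, and $g$ is an arbitrary smooth metric on $\overline B$.

\subsection{The operator and its square}
Fix a $\bg$-orthonormal frame $e_i$ on $\overline B$, with dual frame $e^i$, and use it to trivialize $\wedge^*T^*B$. The frame $be_i$ is $g$-orthonormal. The endomorphisms
\[
c_i=e^i\wedge{}-\iota_{e_i},\qquad\hat c_i=e^i\wedge{}+\iota_{e_i}
\]
are skew-symmetric and symmetric respectively, and
\[
c_ic_j+c_jc_i=-2\delta_{ij},\qquad\hat c_i\hat c_j+\hat c_j\hat c_i=2\delta_{ij},\qquad c_i\hat c_j+\hat c_jc_i=0 .
\]
Write $c(X)=\sum g(X,be_i)c_i$ and $\hat c(X)=\sum\langle X,e_i\rangle\hat c_i$. Let $\alpha_{ij}=g(\nabla^g(be_i),be_j)$ and $\bar\alpha_{ij}=\langle\nabla e_i,e_j\rangle$ be the connection forms of the two metrics. Define
\[
\widetilde\nabla=d+\tfrac14\sum\alpha_{ij}c_ic_j-\tfrac14\sum\bar\alpha_{ij}\hat c_i\hat c_j,\qquad
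\cD_g=\sum c_i\widetilde\nabla_{be_i}+\hat c(\nabla\phi).
\]
The connection $\widetilde\nabla$ is metric, and
\[
[\widetilde\nabla,c(X)]=c(\nabla^gX),\qquad[\widetilde\nabla,\hat c(X)]=\hat c(\nabla X).
\]
Thus $\cD_g$ is a twisted Dirac operator of $g$ plus a symmetric potential. It is formally self-adjoint with respect to $dv_g$, and it exchanges even and odd forms. When $g=\bg$, the connection is the Levi-Civita connection, $\cD_{\bg}=d+d^*+\hat c(\nabla\phi)$, and $\cD_{\bg}\psi_0=0$.

\begin{lemma}
For every form $\Psi$ with coefficients in $\cH$,
\begin{equation}\label{eq:weitz}
\int_B|\cD_g\Psi|^2dv_g=\int_B\Big(|\widetilde\nabla\Psi|_g^2+\big(\tfrac14R_g+|\nabla\phi|^2\big)|\Psi|^2+\langle E_g\Psi,\Psi\rangle\Big)dv_g,
\end{equation}
where $E_g$ is the symmetric endomorphism
\[
E_g=\sum_{i,k}\nabla^2\phi(be_i,e_k)\,c_i\hat c_k-\frac18\sum_{i,j,k,l}\langle Rm(be_i,be_j)e_k,e_l\rangle\,c_ic_j\hat c_k\hat c_l .
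\]
\end{lemma}

\begin{proof}
Let $D=\sum c_i\widetilde\nabla_{be_i}$. The twisting curvature of $\widetilde\nabla$ is
\[
F(X,Y)=-\tfrac14\sum\langle Rm(X,Y)e_k,e_l\rangle\hat c_k\hat c_l .
\]
The Lichnerowicz formula \cite[Theorem II.8.17]{LM} gives
\[
D^2=\widetilde\nabla^*\widetilde\nabla+\tfrac14R_g+\tfrac12\sum c_ic_jF(be_i,be_j).
\]
Moreover $\hat c(\nabla\phi)^2=|\nabla\phi|^2$, and the anticommutator of $D$ with $\hat c(\nabla\phi)$ is $\sum c_i\hat c(\nabla_{be_i}\nabla\phi)$. This proves \eqref{eq:weitz} for smooth compactly supported $\Psi$. Both sides are continuous on $\cH$ by \eqref{eq:phi}.
\end{proof}

The endomorphism $E_g$ contains no derivative of $g$. Let $\ell_g(x)$ denote its lowest eigenvalue at $x$. By \eqref{eq:phi},
\begin{equation}\label{eq:Ebound}
|E_g|\le C\big(\omega^{3/2}|b|+|b|^2\big).
\end{equation}

\begin{lemma}\label{lem:ell}
We have $\ell_{\bg}=-\Delta\phi-\frac14R_{\bg}$, with eigenvector the $0$-form $1$. On forms orthogonal to $1$ we have $E_{\bg}\ge\ell_{\bg}+\omega$. If $|h|\le\frac12$, then
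\begin{equation}\label{eq:ell}
\ell_g\ge-\Delta\phi-\tfrac14R_{\bg}+\tfrac12\langle\nabla^2\phi,h\rangle+\tfrac14\langle Ric,h\rangle-C\omega^2|h|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Work at a point, in a frame that diagonalizes $\nabla^2\phi$. Since $c_i\hat c_i=2e^i\wedge\iota_{e_i}-1$,
\[
E_{\bg}+\tfrac14R_{\bg}=-\Delta\phi+2\sum_i\nabla^2\phi(e_i,e_i)\,e^i\wedge\iota_{e_i}+\mathcal W .
\]
Here $\mathcal W$ is the curvature term in the Weitzenb\"ock formula for $(d+d^*)^2$. It preserves degrees, vanishes on functions, and has norm at most $C\delta\le1$. In positive degrees the middle term is at least $2\omega$ by \eqref{eq:phi}. This proves the first two statements.

Now put $A=E_g-E_{\bg}$, so that $|A|\le C\omega^{3/2}|h|$. Let $\Psi=t\,1+\zeta$ be a unit vector with $\zeta\perp1$. Using $t^2=1-|\zeta|^2$ and $|\zeta|\le1$, we find
\[
\langle E_g\Psi,\Psi\rangle\ge\langle E_g1,1\rangle+\omega|\zeta|^2-4|A||\zeta|\ge\langle E_g1,1\rangle-C\omega^2|h|^2 .
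\]
We have $\langle c_i\hat c_k1,1\rangle=-\delta_{ik}$. For $i\ne j$ and $k\ne l$ we also have $\langle c_ic_j\hat c_k\hat c_l1,1\rangle=\delta_{il}\delta_{jk}-\delta_{ik}\delta_{jl}$. Hence
\[
\langle E_g1,1\rangle=-\langle\nabla^2\phi,b\rangle-\tfrac14\sum_{i,j}\langle Rm(be_i,be_j)e_j,e_i\rangle .
\]
Inserting \eqref{eq:bJ} gives \eqref{eq:ell}.
\end{proof}

\subsection{A scalar inequality}
The next statement assumes no closeness of $g$ to $\bg$.

\begin{proposition}\label{prop:scalar}
For every smooth metric $g$ on $\overline B$ there is a nonzero $\psi\in\cH$ such that
\begin{equation}\label{eq:scalar}
\int_B\Big(|d\psi|_g^2+\big(\tfrac14R_g+|\nabla\phi|^2+\ell_g\big)\psi^2\Big)dv_g\le0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\cD_g^+$ be the bounded operator defined by $\cD_g$ from even forms with coefficients in $\cH$ to odd forms with coefficients in $L^2$. By \eqref{eq:weitz}, \eqref{eq:Ebound} and \eqref{eq:phi}, there is a constant $C_g$, depending on the two metrics, such that forms of either parity satisfy
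\begin{equation}\label{eq:garding}
\|\Psi\|_{\cH}^2\le C_g\big(\|\cD_g\Psi\|_{L^2}^2+\|\Psi\|_{L^2}^2\big).
\end{equation}
The embedding $\cH\subset L^2$ is compact, so $\cD_g^+$ has finite-dimensional kernel and closed range. The operators $\cD^+_{\bg+th}$, $0\le t\le1$, depend norm-continuously on $t$. The index of semi-Fredholm operators is locally constant \cite[Theorem IV.5.17]{Kato}. Therefore $\cD_g^+$ and $\cD_{\bg}^+$ have the same index.

We claim that $\cD_{\bg}^+$ is onto. An odd form $\Psi\in L^2$ orthogonal to its range is smooth in $B$ and solves $\cD_{\bg}\Psi=0$. By \eqref{eq:cutoff},
\[
\|\cD_{\bg}(\eta_j^2\Psi)\|_{L^2}^2\le C\int_B\eta_j^2\,\omega|\Psi|^2dv\le C\|\eta_j^2\Psi\|_{\cH}\|\Psi\|_{L^2}.
\]
So \eqref{eq:garding} bounds $\|\eta_j^2\Psi\|_{\cH}$ independently of $j$, and $\Psi$ has coefficients in $\cH$. Odd forms are pointwise orthogonal to $1$. Hence \eqref{eq:weitz}, Kato's inequality $|d|\Psi||\le|\widetilde\nabla\Psi|$ and Lemma \ref{lem:ell} give
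\[
0\ge Q(|\Psi|)+\int_B\omega|\Psi|^2dv .
\]
Since $Q\ge0$, we get $\Psi=0$, as claimed.

The kernel of $\cD_{\bg}^+$ contains $\psi_0$, so the index is positive. Hence $\cD_g\Psi=0$ for some nonzero $\Psi$ with coefficients in $\cH$. By \eqref{eq:weitz} and Kato's inequality, $\psi=|\Psi|$ satisfies \eqref{eq:scalar}.
\end{proof}

\section{The key functional and its expansion}\label{sec:functional}

The first variation of $\mathcal F$ at $\bg$ is $D\mathcal F\cdot h=-\int_M\langle\cS_f,h\rangle\,dv$. Thus, when $\sigma=R_g-R_{\bg}$, the left side of \eqref{eq:key} is the Taylor remainder
\[
\mathcal F(g)-\mathcal F(\bg)-D\mathcal F\cdot h .
\]
We first estimate it for the weight $\psi_0^2$ on a model ball. The point is that the linear part of \eqref{eq:scalar} at $\psi_0$ is exactly one quarter of this remainder.

\begin{proposition}\label{prop:local}
There is $\varepsilon=\varepsilon(n)>0$ with the following property. Let $(\bg,\phi)$ be a model and $f=e^{-2\phi}$. If a metric $g=\bg+h$ and a continuous function $\sigma$ on $\overline B$ satisfy $R_g\ge R_{\bg}+\sigma$ and $\tau:=|h|+|\sigma|\le\varepsilon$, then
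\[
\int_B\big(f\sigma+\langle\cS_f,h\rangle\big)\,dv\le C\int_B\tau^2\omega^2f\,dv .
\]
\end{proposition}

\begin{proof}
Let $L$ be the symmetric bilinear form on $\cH$ determined by
\begin{align*}
L(\psi,\psi)=\int_B\Big[&\tfrac12(\tr h)\big(|\nabla\psi|^2+(|\nabla\phi|^2-\Delta\phi)\psi^2\big)-h(\nabla\psi,\nabla\psi)\\
&+\big(\tfrac12\langle\nabla^2\phi,h\rangle+\tfrac14\langle Ric,h\rangle+\tfrac14\sigma\big)\psi^2\Big]dv .
\end{align*}
By \eqref{eq:phi} and \eqref{eq:Sf},
\begin{equation}\label{eq:L}
|L(\psi,\psi')|\le C\int_B\tau[\psi][\psi']\,dv,\qquad
L(\psi_0,\psi_0)=\frac14\int_B\big(f\sigma+\langle\cS_f,h\rangle\big)\,dv .
\end{equation}
Take $\psi$ from Proposition \ref{prop:scalar}. Inserting $R_g\ge R_{\bg}+\sigma$, \eqref{eq:ell} and \eqref{eq:bJ} into \eqref{eq:scalar} gives
\[
0\ge Q(\psi)+L(\psi,\psi)-C\int_B\tau^2[\psi]^2dv .
\]
Write $\psi=t\psi_0+\xi$ with $\int_B\xi\psi_0\,dv=0$. By Lemma \ref{lem:gap}, $Q(\psi)=Q(\xi)\ge\mu\|\xi\|_{\cH}^2$ for some $\mu=\mu(n)>0$. Together with \eqref{eq:L}, this gives
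\[
0\ge(\mu-C\varepsilon)\|\xi\|^2_{\cH}+t^2L(\psi_0,\psi_0)-C|t|\int_B\tau[\psi_0][\xi]\,dv-Ct^2\int_B\tau^2[\psi_0]^2dv .
\]
Now use $[\psi_0]\le C\omega\psi_0$ and Young's inequality. For small $\varepsilon$ we obtain
\[
0\ge\frac\mu2\|\xi\|_{\cH}^2+t^2\Big(L(\psi_0,\psi_0)-C\int_B\tau^2\omega^2f\,dv\Big).
\]
Since $\psi\ne0$, this forces $t\ne0$. The expression in parentheses is therefore nonpositive.
\end{proof}

Next we decompose the fixed measure. Suppose $(M,\bg)$ is closed and $|\sec_{\bg}|\le K\le\delta$. For $y\in M$ let $B_y\subset T_yM$ be the open unit ball. The map $\pi_y=\exp_y$ is a local diffeomorphism on $\overline{B_y}$. We give $B_y$ the metric $\pi_y^*\bg$, with volume form $dv_y$. Working in the tangent spaces avoids any assumption on the injectivity radius.

The map $(y,v)\mapsto(y,\exp_yv)$ is a local diffeomorphism from the unit ball bundle to $M\times M$. It pulls the product measure back to $dv_y(v)\,dv(y)$. Reversal of geodesics,
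\[
(y,v)\longmapsto(x,w),\qquad x=\exp_yv,\quad w=-\tfrac d{dt}\big|_{t=1}\exp_y(tv),
\]
is an involution of the ball bundle that covers the exchange of the two factors. It therefore preserves this measure, and $|w|=|v|$. Consequently, for a bounded radial function $k$ on the unit ball and a continuous function $T$ on $M$,
\begin{equation}\label{eq:fubini}
\int_M\int_{B_y}k\,\pi_y^*T\,dv_y\,dv(y)=\int_MT(x)\Big(\int_{B_x}k\,dv_x\Big)dv(x).
\end{equation}
Put $\chi=e^{-2\phi_0}$. This radial function vanishes to infinite order on the unit sphere.

\begin{lemma}\label{lem:Z}
The smooth function $Z(x)=\int_{B_x}\chi\,dv_x$ and the constant $Z_0=\int_B\chi\,dx$ satisfy
\[
|Z-Z_0|+|\nabla Z|+|\nabla^2Z|\le CK .
\]
\end{lemma}

\begin{proof}
The bound on $Z-Z_0$ follows from $dv_x=(1+O(K))\,dw$.

Apply \eqref{eq:fubini} with $k=\chi$ and with $T$ the double divergence of an arbitrary symmetric tensor. Integrate by parts on $M$ and on each $B_y$, and then reverse the geodesics. This yields
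\[
\nabla^2Z(x)=\int_{B_x}(\pi_y)_*\big(\nabla^2\chi(v)\big)\,dv_x(w),
\]
where $(y,v)$ is the reverse of $(x,w)$.

The function $\chi$ is a smooth function of $|v|^2$. Under $d\pi_y$ the gradient of $|v|^2$ becomes $-2w$, by the Gauss lemma, and its Hessian becomes $2\bg+O(K)$. So the integrand is $\partial^2\chi(w)+O(K)$, where $\partial^2\chi$ is the Euclidean Hessian on $T_xM$. Since $\int\partial^2\chi\,dw=0$, we get $|\nabla^2Z|\le CK$. In the same way, $\nabla Z(x)=-\int_{B_x}\partial\chi(w)\,dv_x(w)=O(K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
The statement is invariant under rescaling both metrics by the same constant. We may therefore assume that $K$ equals a small constant depending only on $n$. For $y\in M$ define
\[
f_y=\chi\cdot\pi_y^*(f/Z)=e^{-2(\phi_0+\theta_y)},\qquad\theta_y=-\tfrac12\pi_y^*\log(f/Z).
\]
By \eqref{eq:K} and Lemma \ref{lem:Z}, $|\nabla\theta_y|+|\nabla^2\theta_y|\le C\sqrt K\le\delta$. Thus $(\pi_y^*\bg,\phi_0+\theta_y)$ is a model.

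For small $\varepsilon_1$, Proposition \ref{prop:local} applies to $\pi_y^*g$ and $\pi_y^*\sigma$. After an integration by parts it reads
\[
\int_{B_y}\chi\,\pi_y^*\Big[\frac fZ\,(\sigma-\gamma_{\bg}h)\Big]dv_y\le C\int_{B_y}\omega^2\chi\,\pi_y^*\Big[\frac fZ\,\tau^2\Big]dv_y .
\]
Integrate over $y\in M$ and use \eqref{eq:fubini}. The left side becomes
\[
\int_Mf(\sigma-\gamma_{\bg}h)\,dv=\int_M\big(f\sigma+\langle\cS_f,h\rangle\big)\,dv .
\]
The function $\omega^2\chi$ is bounded and $Z\ge Z_0/2$, so the right side is at most $C\int_Mf\tau^2dv$. This is \eqref{eq:key}.
\end{proof}

\section{Rigidity and convergence with respect to scalar curvature}\label{sec:main}

We begin with rigidity, where the linear term in \eqref{eq:key} dominates the error.

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
We first show that in both cases
\begin{equation}\label{eq:cone}
\langle\cS_f,h\rangle\ge sf|h| .
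\end{equation}
At a point, choose an orthonormal frame that diagonalizes $h$, with eigenvalues $h_1\le\dots\le h_n$. Write $\cS_{ii}$ for the diagonal entries of $\cS_f$. If $h_1\ge0$, then $\langle\cS_f,h\rangle\ge sf\tr h\ge sf|h|$. This covers case (i).

In case (ii) it remains to consider $h_1=-a<0$. The inequality $(1+h_1)(1+h_2)\ge1$ implies $h_1+h_2\ge0$. So $h_i\ge a$ for $i\ge2$, and $|h|=h_n$. Then
\[
\langle\cS_f,h\rangle=a(\tr\cS_f-2\cS_{11})+\sum_{i\ge2}\cS_{ii}(h_i-a)\ge sfa+sf(h_n-a)=sf|h| .
\]
This proves \eqref{eq:cone}.

By \eqref{eq:K} we have $|\cS_f|\le CKf$, and hence $s\le CK$. Put $\sigma=-(R_{\bg}-R_g)_+$, so that $|\sigma|\le\varepsilon_0s$. If $\varepsilon_0(n)$ is small, then Theorem \ref{thm:key} applies, and moreover
\[
C_1K|h|^2\le\tfrac s2|h|,\qquad C_1K^{-1}\sigma^2\le|\sigma| .
\]
Now \eqref{eq:key} and \eqref{eq:cone} give $\frac s2\int_Mf|h|\,dv\le2\int_Mf|\sigma|\,dv$, which is \eqref{eq:stab}. If $R_g\ge R_{\bg}$, then $\sigma=0$ and $h=0$.
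\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ricci}]
Take $f=1$, so that $\cS_f=Ric$. For a unit vector $e$, the number $R-2Ric(e,e)$ is twice the sum of the sectional curvatures of the coordinate planes of an orthonormal basis of $e^\perp$. For an Einstein metric it equals $\frac{n-2}nR$. It is therefore positive in both of the listed cases when $n\ge3$.
\end{proof}

For convergence in measure we return to \eqref{eq:scalar}, and pass to the limit in it instead of expanding it.

\begin{proof}[Proof of Theorem \ref{thm:measure}]
Suppose $R_{\bg}(y)<\kappa(y)$ at some point $y$. Rescale all the metrics by the same large constant, and rescale $\kappa$ accordingly. We may then assume that the unit ball $B$ about $y$, with $\phi=\phi_0$, is a model, and that $\kappa\ge R_{\bg}+\sigma$ on $B$ for a constant $\sigma>0$. After passing to a subsequence, $g_m\to\bg$ almost everywhere on $B$. Define
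\[
a_m=J_mb_m^2,\qquad P_m=J_m\big(\tfrac14(R_{\bg}+\sigma)+|\nabla\phi|^2+\ell_{g_m}\big).
\]
Proposition \ref{prop:scalar} provides nonzero functions $\psi_m\in\cH$ with
\begin{equation}\label{eq:seq}
\int_B\big(|a_m^{1/2}\nabla\psi_m|^2+P_m\psi_m^2\big)\,dv\le0 .
\end{equation}
The eigenvalue $\ell_g$ depends continuously on $b$. Hence, by Lemma \ref{lem:ell},
\[
a_m\to I,\qquad P_m\to P:=\tfrac14\sigma+|\nabla\phi|^2-\Delta\phi\qquad\text{almost everywhere.}
\]

We need two pointwise bounds. Let $\lambda_1,\dots,\lambda_n\in[\Lambda_m^{-1},\Lambda_m]$ be the eigenvalues of $g_m$. The eigenvalues of $a_m$ are $\lambda_i^{-1/2}\prod_{j\ne i}\lambda_j^{1/2}$, so
\[
|a_m|\le\Lambda_m^{n/2},\qquad|a_m^{-1}|\le\Lambda_m^{n/2},\qquad J_m\le\Lambda_m^{n/2}.
\]
By \eqref{eq:Ebound} and Young's inequality, $\ell_{g_m}\ge-\omega^2-C(1+|b_m|^4)$. Together with \eqref{eq:phi} and $|b_m|^4J_m\le\Lambda_m|a_m|$, this gives
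\[
P_m\ge-N_m,\qquad N_m:=C_2\Lambda_m^{(n+2)/2},
\]
for a constant $C_2=C_2(n)>0$. Note that $N_m\to C_2$ almost everywhere.

Normalize $\psi_m$ by $\int_BN_m\psi_m^2\,dv=1$, and put $Y_m=a_m^{1/2}\nabla\psi_m$. Then \eqref{eq:seq} becomes
\begin{equation}\label{eq:seq2}
\int_B|Y_m|^2dv+\int_B(P_m+N_m)\psi_m^2\,dv\le1,
\end{equation}
and both integrands are nonnegative.

Since $a_m^{-1/2}$ is bounded in $L^{4p/n}$, H\"older's inequality shows that $\psi_m$ is bounded in $W_0^{1,q}(B)$, where
\[
\frac1q=\frac12+\frac n{4p},\qquad1<q<2 .
\]
Thus $\psi_m$ is bounded in $L^{q^*}$, with $\frac1{q^*}=\frac1q-\frac1n$. Along a subsequence, $\psi_m\to\psi$ weakly in $W_0^{1,q}$ and almost everywhere, and $Y_m$ converges weakly in $L^2$. We also have $a_m^{-1/2}\to I$ in $L^2$, because $4p/n>2$. So the weak limit of $Y_m$ is $\nabla\psi$, and $\nabla\psi\in L^2$.

The functions $N_m$ are bounded in $L^{2p/(n+2)}$, and the assumption on $p$ gives
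\[
\frac2{q^*}+\frac{n+2}{2p}=1-\frac2n+\frac{n+1}p<1 .
\]
Hence $N_m\psi_m^2$ is bounded in $L^{1+\beta}$ for some $\beta>0$. It converges almost everywhere to $C_2\psi^2$, and therefore also in $L^1$. In particular, $C_2\int_B\psi^2dv=1$.

Weak lower semicontinuity and Fatou's lemma, applied to \eqref{eq:seq2}, now give
\[
\int_B\big(|\nabla\psi|^2+P\psi^2\big)\,dv\le0 .
\]
By \eqref{eq:pot} this implies $\psi\in\cH$, and the inequality reads
\[
Q(\psi)+\frac\sigma4\int_B\psi^2dv\le0 .
\]
This contradicts Lemma \ref{lem:gap}, since $\sigma>0$ and $\psi\ne0$.
\end{proof}

\section{Remarks and further discussion}\label{sec:remarks}

We first examine the curvature hypothesis of Theorem \ref{thm:rigid}. The strict inequality cannot simply be dropped. The product $\mathbb S^{n-1}\times\mathbb S^1$ has $\cS_1\ge0$, and its circle can be lengthened without changing the scalar curvature. A standard duality argument shows, however, that the weak inequality is necessary.

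\begin{proposition}\label{prop:converse}
If a closed metric $\bg$ is locally length rigid, then there is a nonzero nonnegative Radon measure $f$ such that $\cS_f\ge0$ in the sense of distributions.
\end{proposition}

\begin{proof}
No smooth $h$ satisfies both $h>0$ and $\gamma_{\bg}h>0$. Otherwise $\bg+th$ would violate rigidity for all small $t>0$.

Consider the Banach space of pairs consisting of a continuous symmetric $2$-tensor and a continuous function. The subspace of pairs $(h,\gamma_{\bg}h)$ with $h$ smooth misses the open convex cone of positive pairs. By the Hahn--Banach theorem there is a nonzero pair $(T,f)$ of nonnegative measures, the first tensor-valued, with
\[
\int_M\langle T,h\rangle+\int_Mf\,\gamma_{\bg}h=0\qquad\text{for all smooth }h.
\]
This says that $\cS_f=T\ge0$. If $f$ vanished, then so would $T$.
\end{proof}

Next we show that Theorem \ref{thm:measure} fails if no bound at all is placed on $\Lambda_m$.

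\begin{remark}\label{rem:wild}
Let $g_0$ be the round metric on $\mathbb S^n$. Let $\bg$ be a metric on $\mathbb S^n$ whose scalar curvature is negative somewhere, scaled so that its volume satisfies $\Vol(\bg)<2^{-n-1}\Vol(g_0)$. By Vitali's theorem there are finitely many disjoint closed $\bg$-balls, of radii $\frac1m\ge r_1\ge r_2\ge\cdots$, which cover all but volume $\frac1m$.

For large $m$ we can choose disjoint closed $g_0$-balls of the same radii, one after another. Indeed, the doubles of the balls already chosen have total volume less than $\Vol(g_0)$. Identify corresponding balls by oriented normal coordinates. By the disc theorem \cite{Pal}, these identifications extend to a diffeomorphism $\varphi_m$ of $\mathbb S^n$. The metrics $\varphi_m^*g_0$ have scalar curvature $n(n-1)$ and converge to $\bg$ in measure.
\end{remark}

We do not claim that the exponent $\frac{n(n+1)}2$ is optimal. It is also natural to ask whether the pointwise closeness in Theorem \ref{thm:rigid} can be replaced by a volume bound.

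\begin{conjecture}
Let $(M,\bg)$ be closed with $Ric>0$. There is $\varepsilon>0$ such that every metric $g\ne\bg$ with $g\ge\bg$ and $R_g\ge R_{\bg}$ satisfies $\Vol(g)\ge\Vol(\bg)+\varepsilon$.
\end{conjecture}

\begin{remark}
Our argument does not prove this. When $h$ is of order one on a small set, the quadratic error in \eqref{eq:key} is no longer small compared with the linear term.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bam} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).

\bibitem{BG} R. Bettiol and M. J. Goodman, \emph{Extremality and rigidity for scalar curvature in dimension four}, arXiv:2205.00543.

\bibitem{BL} H. Brascamp and E. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. 22 (1976).

\bibitem{Bre} S. Brendle, \emph{Constant mean curvature surfaces in warped product manifolds}, Publ. Math. IH\'ES 117 (2013).

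\bibitem{BM} S. Brendle and F. C. Marques, \emph{Scalar curvature rigidity of geodesic balls in $S^n$}, J. Differential Geom. 88 (2011).

\bibitem{CZ} S. Cecchini and R. Zeidler, \emph{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. 28 (2024).

\bibitem{Dav} H. Davaux, \emph{An optimal inequality between scalar curvature and spectrum of the Laplacian}, Math. Ann. 327 (2003).

\bibitem{FM} A. Fischer and J. Marsden, \emph{Deformations of the scalar curvature}, Duke Math. J. 42 (1975).

\bibitem{GS01} S. Goette and U. Semmelmann, \emph{Spin$^c$ structures and scalar curvature estimates}, Ann. Global Anal. Geom. 20 (2001).

\bibitem{GS02} S. Goette and U. Semmelmann, \emph{Scalar curvature estimates for compact symmetric spaces}, Differential Geom. Appl. 16 (2002).

\bibitem{Gro14} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).

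\bibitem{Gro18} M. Gromov, \emph{A dozen problems, questions and conjectures about positive scalar curvature}, arXiv:1710.05946.

\bibitem{Gro23} M. Gromov, \emph{Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, Vol. 1, World Scientific, 2023.

\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{LM} H. B. Lawson and M.-L. Michelsohn, \emph{Spin Geometry}, Princeton University Press, 1989.

\bibitem{Lee} M.-C. Lee, \emph{Quantification of scalar curvature under $C^0$ convergence using smoothing}, arXiv:2604.17759.

\bibitem{LY} Y.-J. Lin and W. Yuan, \emph{Deformations of $Q$-curvature II}, Calc. Var. Partial Differential Equations 61 (2022).

\bibitem{Lla} M. Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. 310 (1998).

\bibitem{MY} L. Mazurowski and X. Yao, \emph{Quantification of $C^0$ convergence in dimension three}, arXiv:2604.14087.

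\bibitem{Pal} R. Palais, \emph{Extending diffeomorphisms}, Proc. Amer. Math. Soc. 11 (1960).

\bibitem{SD} Y. Sun and X. Dai, \emph{Gromov rigidity of bi-invariant metrics on Lie groups and homogeneous spaces}, SIGMA 16 (2020), 068.

\bibitem{Wit} E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. 17 (1982).

\bibitem{Yuan} W. Yuan, \emph{Volume comparison with respect to scalar curvature}, Anal. PDE 16 (2023).

\bibitem{Zha} W. Zhang, \emph{Nonnegative scalar curvature and area decreasing maps}, SIGMA 16 (2020), 033.

\end{thebibliography}

\end{document}
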